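# Batchelor's Closed Wake, the Sadovskii Vortex, and the Zero-Viscosity Limit of Steady Flow Past an Obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batchelor proposed in 1956 that steady viscous flow past an obstacle tends, at infinite Reynolds number, to an Euler flow with a closed eddy of uniform vorticity. Later asymptotics and computations identified this eddy with the Sadovskii vortex, a touching pair of vortex patches. We prove that steady Navier–Stokes solutions can have such a limit. The obstacle is a fixed pair of flat plates with fixed Navier friction. There is no body force, and the stream is uniform at infinity. For an open set of friction coefficients and every small viscosity we construct a steady solution, and along subsequences these solutions converge uniformly to a Sadovskii vortex standing between the plates. The wake of the first plate supplies the vorticity of the eddy, and an exact drag identity constrains its position. The same data admit a second family of solutions converging to potential flow, so the steady inviscid limit is not unique.

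## 1 Introduction

### 1.1 Closed Wakes in Steady Flow Past an Obstacle

Prandtl and Batchelor [2] observed that a small viscosity makes the vorticity of a steady plane flow uniform in each region of closed streamlines. Batchelor [3] then proposed that steady flow past an obstacle converges to an Euler flow with a bounded eddy of this kind and no drag. The theories of Smith [25], Peregrine [21] and Chernyshenko [6], and the computations of Fornberg [14], refined the proposal: on its own scale, the eddy should be the touching pair of uniform vortices found by Sadovskii [23, 24]. To our knowledge, it has not been proved for any obstacle that steady Navier–Stokes solutions have such a limit. We prove this for a fixed obstacle with Navier's friction law.

Write $z=(x,y)$, and identify $X\in\mathbb R$ with $(X,0)$. The obstacle consists of the plates $P_1=[-2,-1]$ and $P_2=[1,2]$ on the $x$-axis, with friction coefficients $0<\alpha_1\le\alpha_2$. Put $\alpha(x)=\alpha_j$ on $P_j$ and $\alpha=0$ elsewhere. The problem is
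$$
\begin{aligned}
&u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \nabla\cdot u=0 &&\text{in }\mathbb R^2\setminus(P_1\cup P_2),\\
&u_2=0,\quad \pm\partial_yu_1(x,0\pm)=\alpha u_1 &&\text{on the plates},\\
&u\to e_1 &&\text{as }|z|\to\infty .
\end{aligned}\tag{1}
$$
By a solution we mean a continuous field with bounded vorticity and $\nabla u\in L^2$, smooth off the plates and up to their open faces.

We seek mirror-symmetric solutions and work in $\mathbb H=\{y>0\}$. Let $u=(\psi_y,-\psi_x)$, and call $w=\Delta\psi$ the vorticity (this is minus the usual one). Let $G$ be the Dirichlet Green operator of $-\Delta$ in $\mathbb H$, with kernel
$$G(z,z')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|z-z'|^2}\Big).$$
It suffices to find $w\in L^{7/4}\cap L^\infty(\mathbb H)$ such that $\psi=y-Gw$ and
$$
u\cdot\nabla w=\nu\Delta w\ \text{ in }\mathbb H,\qquad w=\alpha u_1\ \text{ on }\partial\mathbb H. \tag{2}
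$$
Indeed, the odd extension of $\psi$ then satisfies the vorticity equation off the plates, and $u\to e_1$ uniformly. Smoothness follows by elliptic bootstrap. The pressure is defined in $\mathbb H$ and extended evenly.

A *Sadovskii patch* is a pair $(E,V)$, with $E\subset\mathbb H$ bounded and open, such that
$$
E=\{G1_E>Vy\},\qquad |E|=1,\qquad \int_E xy=0 .
$$
Let $\mathcal S$ be the set of these pairs. For $R>0$ and $X\in\mathbb R$, the corresponding *Sadovskii vortex* $U$ has stream function
$$
\psi=y-\omega\,G1_{X+RE},\qquad \omega=\frac1{RV}. \tag{3}
$$
It is a steady Euler flow. Its vorticity equals $\omega$ in the eddy $\{\psi<0\}=X+RE$ and vanishes in the rest of $\mathbb H$. Proposition 1 shows that the eddy meets its mirror image along a segment ending at two stagnation points.

### 1.2 Prior Work

Sadovskii patches were constructed as Euler flows by Huang and Tong [18] and by Choi, Jeong and Sim [8], so $\mathcal S\ne\emptyset$. The geometry of variational ones is studied in [27].

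On the viscous side, Fei, Gao, Lin and Tao [13] constructed Prandtl–Batchelor flows in a disk. Drivas, Iyer and Nguyen [10] treated the boundary layer that selects the vorticity of such an eddy. In those works the eddy fills a container and is driven by the moving wall. Gui, Xie and Xu [16] derive restrictions on the Euler flows that can arise as limits. Our eddy is bounded by a free separatrix with stagnation points and touches no wall.

For no-slip obstacles in the plane, even existence at large Reynolds number is open [17, 26].

We borrow several techniques:

- The slice argument of Lemma 1 is the infinitesimal Steiner symmetrization used in [15].
- The lift to $\mathbb R^4$ appears in [4], and integral moving planes in [5].
- The thresholding step in Section 3 is related to the iteration of [11].
- Theorem 4 combines Moser's logarithmic estimate [19] with level curves of the vorticity, a tool of Amick [1].
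- The boundary-layer variables in Theorem 5 are those of [7, 20].
- Identity (8) is a steady form of the relation between drag, vorticity flux across potential streamlines, and the energy of the rotational flow [12, 22]. We derive the version we need.

### 1.3 Results on the Zero-Viscosity Limit

**Theorem 1.** *There is an absolute constant $C_0$ with the following property. Suppose that*
$$
C_0\,\alpha_1\le\alpha_2\le C_0^{-1}\alpha_1^{4/3}. \tag{4}
$$
*Then for all sufficiently small $\nu>0$ there are symmetric solutions $u^\nu$ of (1) such that every sequence $\nu\to0$ has a subsequence along which*
$$u^\nu\to U\ \text{ uniformly on }\mathbb R^2,\qquad \nabla u^\nu\to\nabla U\ \text{ in }L^2(\mathbb R^2),$$
*where $U$ is a Sadovskii vortex (3). Its eddy lies strictly between the plates, its size satisfies $C_0^{-1}\alpha_1^{-1}\le R\le C_0\alpha_1^{-2/3}$, and*
$$
\int\alpha\,U_1(1-U_1)\,dx=V^{-2}. \tag{5}
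$$

Integrals in $dx$ that contain $\alpha$ are taken along the axis.

*Remark 1.* The drag equals $2\nu\int\alpha u_1^\nu\,dx$, so it vanishes in the limit, as Batchelor predicted. By (5), the drag divided by $2\nu$ tends to $V^{-2}+\int\alpha U_1^2\,dx$. The first term is the dissipation inside the eddy, and the second is the frictional loss at the plates.

*Remark 2.* The obstacle, the friction and the far field do not depend on $\nu$. The theorem does not treat Batchelor's original case of a no-slip bluff body, which remains open. We make no claim about stability, and we neither use nor prove uniqueness of the Sadovskii patch.

A much easier argument gives a second family of solutions.

**Theorem 2.** *For all sufficiently small $\nu$, problem (1) also has symmetric solutions that converge uniformly to $e_1$ as $\nu\to0$. Under (4), therefore, neither the steady solution nor its inviscid limit is unique.*

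### 1.4 Results on Transport of Vorticity into the Eddy

Both theorems rest on the study of (2) as a linear problem for $w$, with $u$ given. We call $u$ *admissible* if:

- $\psi=y-Gq$ for some $q\in L^{7/4}\cap L^\infty$;
- there are $0<r\le1/6$ and $0\le X\le1-3r$ such that $|u-e_1|\le1/4$ and $\psi>0$ in $\mathbb H\cap\{|z-X|\ge r\}$.

A bounded solution of (2) satisfies
$$
\int_{\mathbb H} w\,(u\cdot\nabla\varphi+\nu\Delta\varphi)=-\nu\int\alpha u_1\varphi_y\,dx \tag{6}
$$
for every $\varphi\in W^{2,3}(\mathbb H)$ of bounded support that vanishes on the axis.

**Theorem 3.** *Let $u$ be admissible with $\|q\|_2\le N$, and let $\nu\le\nu_0(\alpha_2,N)$. Then (2) has a unique solution $w\in L^2\cap L^\infty$. It depends continuously in $L^2$ on $u$ in the uniform norm, and*
$$
0<w\le2\alpha_2\min\{1,e^{(2x-y+5)/(4\nu)}\},\qquad \sup_{x\ge2}\int_0^\infty yw\,dy\le1,\qquad \int_{x>4}x^{1/4}w^2\le\nu^{1/4}. \tag{7}
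$$
*If moreover $Gq$ is bounded and $w-q$ has bounded support, then*
$$
\int(w-q)\,u_2=\nu\mathcal M,\qquad \mathcal M:=\int wq-\int\alpha u_1(1-u_1)\,dx. \tag{8}
$$

The next theorem is a Prandtl–Batchelor principle that requires no information about stagnation points.

**Theorem 4.** *(a) In the setting of Theorem 3, let $\delta>0$ and $\kappa=\nu\delta^{-2}\int_{\psi<0}|q|$. On each component of $\{\psi<-2\delta\}$, the oscillation of $\log w$ is at most $C(\kappa+\sqrt\kappa)$, with $C$ absolute.*

*(b) Let $\nu_n\to0$, and let $u_n$ be admissible with $q_n$ bounded in $L^{7/4}\cap L^\infty$. Suppose that $u_n\to u$ uniformly and $w_n\rightharpoonup w$ in $L^2$. Then $w$ has bounded support and $\int wu_2=0$. On each component of $\{\psi<0\}$, $w_n$ converges locally uniformly to a constant. If $\Delta\psi\ge0$, then $w_n\to0$ locally uniformly in $\{\psi>0\}$.*

The last theorem measures how much vorticity the eddy receives.

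**Theorem 5.** *In Theorem 4(b), suppose that $u$ is a Sadovskii vortex (3), that $q_n\to\omega1_{X+RE}$ in $L^2$, and that the radii $r_n$ are bounded away from zero. Then the limit $\theta$ of $w_n$ in the eddy satisfies*
$$c_1\alpha_1\sqrt R\le\theta\le2\alpha_1,$$
*with $c_1>0$ absolute.*

For a true solution, $\theta$ must equal $\omega=1/(RV)$, and $\mathcal M$ must vanish. We meet these two conditions by adjusting the size and the position of the eddy.

## 2 Preliminaries

### 2.1 Sadovskii patches

A *slice* of a bounded open set $O\subset\mathbb H$ is a connected component of one of its horizontal sections.

**Lemma 1.** *Let $Q\ge0$ be bounded, zero outside $O$, and constant on each slice. Let $A$ be the union of the slices whose midpoint exceeds a given number. Then $\int_AQ\,\partial_xGQ\le0$. The inequality is strict unless $Q=0$ a.e. on $A$ or a.e. on $O\setminus A$.*

*Proof.* The kernel $\partial_xG$ is locally integrable and antisymmetric, so only pairs in $A\times(O\setminus A)$ contribute. Take slices $(a,b)\subset A$ and $I'\subset O\setminus A$. The function $g(x)=\int_{I'}G\,dx'$ is a strictly decreasing function of the distance from $x$ to the midpoint of $I'$. Since $(a,b)$ has the larger midpoint, $g(b)-g(a)<0$. Now sum over slices and integrate over the two heights. ∎

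Let $B=(-L,L)\times(0,L)$ with $L\ge1$, and let $\mu\ge0$. We call $(E,V,\mu)$ a *constrained patch* if
$$E=\{z\in B:\ G1_E>(V+\mu x^2)y\},\qquad |E|=1,$$
and if, when $\mu=0$, also $\int_Exy=0$. Write $\phi_E=G1_E$ and $v_E=\phi_E/y$. The function $v_E$ is continuous on $\overline{\mathbb H}$.

**Proposition 1.** *There is an absolute constant $C$ such that the following hold.*

*(a) If $(E,V)\in\mathcal S$, then $v_E$ is even in $x$ and strictly decreasing in $|x|$, and $\partial_yv_E<0$ in $\mathbb H$. Moreover,*
$$C^{-1}\le V\le C,\qquad (-C^{-1},C^{-1})\times(0,C^{-1})\subset E\subset\{|z|<C\}.$$

*(b) The set $\mathcal S$ is compact in $L^1\times\mathbb R$. If $L>C$, every sequence of constrained patches with $\mu\to0$ has a subsequence converging to an element of $\mathcal S$.*

By (a), $E=\{|x|<\ell,\ 0<y<H(x)\}$. Here $H$ is even, $C^1$ on $(-\ell,\ell)$, and decreases continuously to $0$ as $|x|\uparrow\ell$.

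*Proof.* Every element of $\mathcal S$ is a constrained patch with $\mu=0$ for large $L$. We therefore study constrained patches, and drop the subscript $E$.

**Step 1: symmetry in $x$.** Let $A$ be the union of the slices with positive midpoint. On such a slice, $\phi-(V+\mu x^2)y$ vanishes at the left end and is nonnegative at the right end. Hence $\int_A\phi_x\ge2\mu\int_Axy\ge0$.

If $|A|>0$, Lemma 1 forces $\mu=0$ and $|E\setminus A|=0$, which contradicts $\int_Exy=0$. Negative midpoints are excluded in the same way. So almost every section of $E$ is a centered interval, and $v$ is even and strictly decreasing in $|x|$. Steps 2–4 concern the case $\mu=0$.

**Step 2: monotonicity in $y$.** Regard $v$ as a function on $\mathbb R\times\mathbb R^3$, with $y=|\mathbf y|$. It is then the Newtonian potential of $f=1_E/|\mathbf y|$, and it is $C^1$ off the axis.

For $t>0$, let $z^t$ be the reflection of $z$ in $\{\mathbf y_1=t\}$. Consider the property that $f(z^t)\ge f(z)$ a.e. in $\{\mathbf y_1>t\}$. It holds for large $t$ and is closed in $t$. When it holds, the two sides are not identical, because $f$ has bounded support and is symmetric about $\mathbf y_1=0$. The potential formula then gives
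$$v(z^t)>v(z)\ \text{ for }\mathbf y_1>t,\qquad \partial_{\mathbf y_1}v<0\ \text{ on }\mathbf y_1=t .$$
By compactness, $v(z^{t'})>v(z)$ on $\overline E\cap\{\mathbf y_1>t'\}$ for all $t'$ near $t$. Reflection decreases $|\mathbf y|$ there, so the property holds at $t'$. It thus holds for all $t>0$, and $v_y<0$.

In particular, if $(x,y)\in E$, then $E$ contains $[-|x|,|x|]\times(0,y]$.

**Step 3: the height.** Rescale so that $\sup\{t:(t,t)\in E\}=1$, giving up the normalization of area. Then
$$(-1,1)\times(0,1)\subset E\subset\{|x|<1\}\cup\{y<1\}.$$
Since $E\ne B$, the point $(1,1)$ lies in the rescaled box, so $V=v(1,1)\ge c$.

Let $h$ be the height of $E$, $\ell$ its half-length, and $b(y)$ its half-width at height $y$. Suppose $h\ge16$. Since $G((1,1),z')\ge c/y'$ for $|x'|\le1$ and $y'\ge2$, we have $V\ge c+c\,b(\sqrt h)\log h$.

On the other hand, $V\le v(0,h)$. The part of $E$ below height $\sqrt h$ contributes at most $C/h$ to $v(0,h)$, because $G\le yy'/(\pi|z-z'|^2)$. The rest contributes at most $Cb(\sqrt h)$, because $G\le\frac1{2\pi}\log\frac{h+y'}{h-y'}$. Comparing the two bounds gives $h\le C$. If $L$ exceeds an absolute constant, $E$ therefore does not reach the top of $B$.

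**Step 4: the length.** Let $H(x)$ be the height of $E$ above $x$. For $0<a<\ell$,
$$V\le v(\ell,0)=\frac1{2\pi}\int\log\Big(1+\frac{H(x)^2}{(\ell-x)^2}\Big)dx\le H(\ell-a)+\frac{h^2}{a}.$$
Taking for $a$ a large constant shows that $I:=\int_Ey\ge c(\ell-C)$.

Put $K=\int_E\phi=\int|\nabla\phi|^2$ and $K_1=\int\phi_x^2$. Integration by parts gives
$$\int_Ex\phi_x=K_1-K/2,\qquad \int_Ey\phi_y=K/2-K_1 .$$
The function $\Phi=\phi-Vy$ vanishes at the top of each column of $E$ and is nonnegative at the ends of each slice. Thus $\int_Ey\Phi_y=-\int_E\Phi$ and $\int_Ex\Phi_x\ge-\int_E\Phi$. These relations read
$$\tfrac32K=K_1+2VI,\qquad K_1+\tfrac12K\ge VI,$$
and they imply $VI\le4K_1$.

Finally,
$$\phi_x=\int_0^h\big[G(\cdot,(-b(y'),y'))-G(\cdot,(b(y'),y'))\big]\,dy' .$$
Each kernel has a logarithmic pole and is $O(1/|z-z'|)$. Their difference is $O(\ell/|z|^2)$ for $|z|\ge C\ell$. So $K_1\le C\log(2+\ell)$, and hence $\ell\le C$.

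The rescaled area thus lies between $2$ and $C$. Undoing the scaling gives the bounds in (a). If $L>C$, monotonicity of $v$ shows that $E=\{v>V\}$, so $(E,V)\in\mathcal S$.

**Step 5: compactness.** Take constrained patches with $\mu_n\to0$. Along a subsequence, $1_{E_n}\rightharpoonup\zeta$, $v_{E_n}\to G\zeta/y$ uniformly, and $V_n\to V$. In $B$ we have $\zeta=1$ where $G\zeta>Vy$ and $\zeta=0$ where $G\zeta<Vy$. On $\{G\zeta=Vy\}$ we have $\zeta=-\Delta(G\zeta-Vy)=0$ a.e.

So $\zeta$ is the indicator of a constrained patch with $\mu=0$, centered by Step 1, and the convergence is strong. This proves (b). ∎

We now fix an absolute constant $L$, larger than the $C$ of Proposition 1, such that for all $(E,V)\in\mathcal S$,
$$
|\nabla\phi_E|+v_E\le V/10\ \text{ for }|z|\ge L/2,\qquad \frac{c}{x^2}\le v_E(x,0)\le\frac C{x^2}\ \text{ for }|x|\ge L. \tag{9}
$$
We also fix a closed disk $D$ contained in every such $E$.

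### 2.2 A compact class of wakes

Let $\mathcal W_M$ be the set of functions $\varrho$ on $\mathbb H$ such that
$$|\varrho|\le M,\qquad \int(1+|x|)^{1/4}\varrho^2\le M,\qquad \int_0^\infty y|\varrho|\,dy\le M\ \text{ for a.e. }x.$$
It is convex, and it is compact and metrizable in the weak topology of $L^2$.

**Lemma 2.** *The set $\mathcal W_M$ is bounded in $L^{7/4}$, and $|G\varrho|\le CM$ on it. The map $\varrho\mapsto\nabla G\varrho$ is continuous from $\mathcal W_M$, with the weak topology, to $C_0(\overline{\mathbb H})$.*

*Proof.* Put $e(x)=\int\varrho^2dy$. Then $\int|\varrho|\,dy\le C(Me)^{1/3}$, so $\int|\varrho|^{7/4}dy\le C_Me^{5/6}$. By Hölder's inequality,
$$\int_{|x|>T}e^{5/6}dx\le M^{5/6}\Big(\int_{|x|>T}(1+|x|)^{-5/4}dx\Big)^{1/6}.$$
Together with the moment bound, this shows that $\mathcal W_M$ is bounded in $L^{7/4}$, with uniformly small tails. Since $|\nabla G|\le C/|z-z'|$, the tails contribute uniformly little to $\nabla G\varrho$. On uniformly bounded functions with a fixed bounded support, $\nabla G$ is compact. This proves the continuity.

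The bound on $G\varrho$ follows from $G(z,z')\le C\frac{y'}y\log\big(1+\frac{y^2}{(x-x')^2}\big)$. ∎

## 3 Proof of Theorems 1–2

We use Theorems 3–5, whose proofs in Section 4 are independent of this section.

### 3.1 Proof of Theorem 1

**Step 1: the ranges of size and position.** Let $V_-$ and $V_+$ be the extreme values of $V$ on $\mathcal S$. Put
$$R_-=\frac1{4V_+\alpha_1},\qquad R_+=\Big(\frac2{c_1V_-\alpha_1}\Big)^{2/3}.$$
Condition (4) forces $\alpha_1\ge C_0^6$, so $R_-<R_+\le1/(6L)$ if $C_0$ is large. For $R\in[R_-,R_+]$ and $\xi\in[0,1]$, let $X=\xi(1-3LR)$. Every Sadovskii vortex with these parameters satisfies
$$
\omega>2\alpha_1\ \text{ if }R=R_-,\qquad \omega<c_1\alpha_1\sqrt R\ \text{ if }R=R_+ . \tag{10}
$$

On the plates, (9) shows that $U_1\ge3/4$ and that $1-U_1$ is comparable to $R^2/(x-X)^2$. Hence $\int\alpha U_1(1-U_1)\,dx$ is at most $C\alpha_2R_+^2\le C/C_0$ when $\xi=0$. It is at least $c\alpha_2R_-\ge cC_0$ when $\xi=1$. We fix $C_0$ so large that $\mathcal M_0:=V^{-2}-\int\alpha U_1(1-U_1)\,dx$ satisfies
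$$
\mathcal M_0>0\ \text{ if }\xi=0,\qquad \mathcal M_0<0\ \text{ if }\xi=1. \tag{11}
$$

**Step 2: a fixed-point map.** We use the coordinates of the eddy, writing $\hat f(z)=f(X+Rz)$. Let $\mathcal K$ be the set of quadruples $(\zeta,\varrho,R,\xi)$ with
$$0\le\zeta\le1_B,\quad \int\zeta=1,\quad \varrho\in\mathcal W_M,\quad R\in[R_-,R_+],\quad \xi\in[0,1].$$
With the weak $L^2$ topology on the first two entries, $\mathcal K$ is convex and compact. We will choose $M$, then $\delta$, then $\mu_0$, and finally take $\nu$ small.

Let $\chi(t)=\min\{1,(2-t)_+\}$ and $h_\nu(t)=\min\{1,t_+/\nu\}$. For a point of $\mathcal K$, define
$$\phi=G(\zeta+\varrho),\qquad d=\min_{\mathcal S}\|\nabla\phi-\nabla\phi_E\|_\infty,$$
$$\chi_1=\chi(d/\delta),\qquad \chi_2=\chi(d/(2\delta)),\qquad \mu=\mu_0(1-\chi_2).$$
Let $V$ be the number for which
$$\sigma=1_B\,h_\nu\big(\phi-(V+\mu x^2)y\big)$$
has integral $1$. The integral decreases continuously from $|B|$ to $0$ as $V$ increases. The decrease is strict where the integral equals $1$, because the argument of $h_\nu$ then lies in $(0,\nu)$ on an open set. So $V$ is unique, continuous on $\mathcal K$, and bounded uniformly in $\nu\le1$. Put
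$$\lambda=\chi_2\,\frac{\int xy\,\sigma}{\int y\,\sigma},\qquad \zeta'=\sigma(\cdot+\lambda e_1).$$

Consider any sequence along which $d,\mu,\nu\to0$. By Proposition 1, a subsequence satisfies $\nabla\phi\to\nabla\phi_E$ and $\phi/y\to v_E$ uniformly, for some $(E,V_E)\in\mathcal S$. Since $\partial_yv_E<0$, it follows that $V\to V_E$, $\sigma\to1_E$ in $L^2$, and $\lambda\to0$. Also
$$\int(\zeta'-\sigma)\phi_x=-\lambda\int\bar\sigma\,\phi_{xx},\qquad \bar\sigma=\int_0^1\sigma(\cdot+t\lambda e_1)\,dt .$$
Here $\bar\sigma\to1_E$ strongly and $\phi_{xx}\rightharpoonup\partial_x^2\phi_E$ weakly in $L^2$. So the last integral tends to $\int_E\partial_x^2\phi_E=-\int|\nabla\partial_x\phi_E|^2<0$.

Consequently, if $\delta,\mu_0,\nu$ are small and $d\le4\delta$, the following hold.

- **(N1)** We have $V_-/2\le V\le2V_+$ and $|\lambda|<L/2$. For $|z|\ge L/2$ we have $|\nabla\phi|\le V/4$ and $\phi<Vy$.
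- **(N2)** The set $\{\phi>Vy\}$ contains $D$ and meets the line $x=0$ in a single interval.
- **(N3)** If $\int(\zeta'-\sigma)\phi_x=0$, then $\lambda=0$.

Property (N2) uses only that $(\nabla\phi,V)$ is uniformly close to some $(\nabla\phi_E,V_E)$. So it holds also for limits of such pairs.

When $d\le4\delta$, put $\omega=1/(RV)$ and define $q$ by $\hat q=\omega(\zeta+\varrho)$. Then $\psi=y-Gq$ satisfies $\hat\psi=R(y-\phi/V)$. By (N1), its velocity is admissible with $r=LR$. Let $w$ and $\mathcal M$ be given by Theorem 3, and let $\theta$ be the mean of $\hat w$ over $D$. Define
$$
\varrho'=\chi_1\frac{\hat w-\theta\sigma}{\max\{\theta,\omega\}},\qquad R'=\Pi\big(R+\chi_1(\omega-\theta)\big),\qquad \xi'=\Pi(\xi+\chi_1\mathcal M),
$$
where $\Pi$ is the nearest-point projection onto the relevant interval. When $d>4\delta$, set $(\varrho',R',\xi')=(0,R,\xi)$.

We have $|\varrho'|\le\hat w/\omega+\sigma$, and the bounds (7) do not involve $N$. So we can fix $M$, depending only on $\alpha_1,\alpha_2$, such that $\varrho'\in\mathcal W_M$ for small $\nu$. By (N1), $\zeta'\le1_B$.

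The resulting map $\mathcal K\to\mathcal K$ is continuous by Lemma 2 and Theorem 3. In $\int wq$, the factor $w$ converges strongly and $q$ weakly. The Schauder–Tychonoff theorem gives a fixed point for each small $\nu$.

Take any sequence $\nu_n\to0$ with corresponding fixed points. Pass to a subsequence along which all the scalars converge and $\zeta_n,\varrho_n,\sigma_n$ converge weakly. Then $\nabla\phi_n$ converges uniformly. We write limits without the index $n$. It suffices to show that, along a further subsequence, the fixed points solve (2) with $q_n=w_n$ and converge as claimed.

**Step 3: the fixed points stay near $\mathcal S$.** Suppose that $d_n\ge2\delta$ along a subsequence. Then $\varrho=0$, $\phi=G\zeta$ and $\zeta=\sigma(\cdot+\lambda e_1)$.

Put $\Phi=\phi-(V+\mu x^2)y$. In $B$ we have $\sigma=1$ where $\Phi>0$ and $\sigma=0$ where $\Phi<0$. Hence $\int\Phi(\sigma-\zeta)\ge0$.

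Translation preserves $\int y\sigma$ and $\int\sigma G\sigma$. Since $\lambda$ lies between $0$ and the $y$-weighted centroid of $\sigma$, we also have $\int x^2y(\sigma-\zeta)\ge0$. Therefore
$$0\le\int(\sigma-\zeta)\,G\zeta=-\tfrac12\int|\nabla G(\sigma-\zeta)|^2 .$$
Thus $\sigma=\zeta$ and $\lambda=0$. On $\{\Phi=0\}$ we have $\zeta+2\mu y=-\Delta\Phi=0$ a.e.

So $\zeta$ is the indicator of a constrained patch with $\mu\le\mu_0$. (If $\mu=0$, then $\chi_2=1$, and $\lambda=0$ is the centering condition.) By Proposition 1(b), we can choose $\mu_0$ so small that all such patches have $d<\delta$. This is a contradiction.

Hence, for large $n$, we have $d_n<2\delta$, $\chi_{2,n}=1$, $\mu_n=0$, and $\sigma_n=h_{\nu_n}(\phi_n-V_ny)$ on all of $\mathbb H$. We may assume that $w_n\rightharpoonup w$, so Theorem 4(b) applies.

**Step 4: the limit is a Sadovskii vortex.** The function $\sigma_n\partial_x\phi_n$ is the $x$-derivative of a function of bounded support, so $\int\sigma\phi_x=0$. Theorem 4(b) gives $\int\hat w\phi_x=0$. Hence $\int\varrho\phi_x=0$.

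The function $Q=\zeta+\varrho$ has bounded support, so $\int Q\phi_x=0$ by antisymmetry of $\partial_xG$. Thus $\int(\zeta-\sigma)\phi_x=0$. The factor $\int\bar\sigma\phi_{xx}$ in Step 2 stays bounded away from zero, so $\lambda=0$. Therefore
$$Q=\Big(1-\frac{\chi_1\theta}{\max\{\theta,\omega\}}\Big)\sigma+\frac{\chi_1\hat w}{\max\{\theta,\omega\}}\ge0 .$$

Let $O=\{\phi>Vy\}$. By Theorem 4(b), $Q$ vanishes on $\{\phi<Vy\}$ and is constant on each component of $O$. These constants are positive, since $\phi-Vy$ is positive in $O$ and zero on $\partial O$. On $\{\phi=Vy\}$ we have $Q=-\Delta\phi=0$ a.e.

The function $\phi$ takes equal values at the two ends of each slice of $O$. So the integral in Lemma 1 vanishes for every threshold, and almost all slices have the same midpoint $x_0$. It follows that $\phi$ is strictly decreasing in $|x-x_0|$. Then $\{\phi=Vy\}$ is a null set, $\sigma=1_O$, and $\lambda=0$ gives $x_0=0$.

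By (N2), $O$ is connected and contains $D$. Hence $\hat w=\theta1_O$, $\varrho=0$, and $(O,V)\in\mathcal S$. In particular $d_n\to0$, so $\chi_{1,n}=1$ for large $n$.

By Theorem 4(b) and (7), $w_n\to\theta1_{X+RO}$ strongly in $L^2$. The functions $\sigma_n$ and $\zeta_n$ converge strongly to $1_O$. So $q_n\to\omega1_{X+RO}$ in $L^2$, and Theorem 5 applies.

**Step 5: the two scalar conditions.** Suppose that $\theta_n\ne\omega_n$ along a subsequence. The equation $R_n'=R_n$ leaves two possibilities: $R_n=R_-$ with $\omega_n<\theta_n$, or $R_n=R_+$ with $\omega_n>\theta_n$. In the limit, each contradicts (10) and Theorem 5. So $\theta_n=\omega_n$ for large $n$.

It follows that $\int w_nq_n\to\omega^2R^2=V^{-2}$, and so $\mathcal M_n\to\mathcal M_0$. If $\mathcal M_n\ne0$ along a subsequence, then either $\xi_n=0$ with $\mathcal M_n<0$, or $\xi_n=1$ with $\mathcal M_n>0$. Each contradicts (11). So $\mathcal M_n=0$ for large $n$, and (5) holds.

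**Step 6: the fixed points are exact solutions.** For large $n$, the equation $\varrho_n'=\varrho_n$ now reads
$$\hat q_n-\hat w_n=\omega_n(\zeta_n-\sigma_n).$$
The right side has bounded support, and $Gq_n$ is bounded by Lemma 2. Since $\mathcal M_n=0$, identity (8) gives $\int(\zeta_n-\sigma_n)\partial_x\phi_n=0$. By (N3), $\lambda_n=0$.

Hence $q_n=w_n$, and we have a solution of (1). The velocities converge uniformly. The $L^2$ convergence of the vorticities gives that of the gradients. ∎

### 3.2 Proof of Theorem 2

For $q\in\mathcal W_M$, let $a=\|\nabla Gq\|_\infty$. If $a\le1/4$, the velocity of $y-Gq$ is admissible, and we set $q'=\chi(8a)w$. Otherwise we set $q'=0$. As before, for suitable $M$ and small $\nu$ this map has a fixed point, which must have $a<1/4$.

As $\nu\to0$, every limit of fixed points satisfies $\Delta\psi\ge0$ and $\psi>0$ in $\mathbb H$. Theorem 4(b) gives $q\rightharpoonup0$, so $a\to0$ by Lemma 2. For small $\nu$ we therefore have $\chi(8a)=1$ and $q=w$. ∎

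## 4 Proof of Theorems 3–5

### 4.1 Proof of Theorem 3

Constants here may depend on $\alpha_2$. We first solve (2) in $(-T,T)\times(0,T)$, with zero data on the three new sides. The maximum principle gives $0<w\le2\alpha_2$. Where $2x-y+5<0$, we have $|u-e_1|\le1/4$, and $e^{(2x-y+5)/(4\nu)}$ is a supersolution. This proves the first bound in (7).

For $a\ge2$, test the equation with $\psi\eta$, where $\eta(x)=\min\{1,e^{(a-x)/(2\nu)}\}$. Note that $\nu\eta''=\frac12|\eta'|-\frac12\delta_a$. The terms on the new sides have a favorable sign, and we obtain
$$
\frac12\int_{x=a}w\psi\,dy+\int w|\eta'|\Big[\psi\Big(u_1-\frac12\Big)+2\nu\psi_x\Big]\le\nu\int w|q|+\nu\int\alpha u_1^2\,dx .
$$
For $x\ge2$ we have $\psi\ge3y/4$, and the bracket is at least $3y/16-\nu/2$. So the second integral is at least $-C\nu^2$.

Put $Y=\int_{x>4}x^{1/4}w^2$, which is finite on the truncated domain. Since $\|w\|_2^2\le C+Y$,
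$$
m:=\sup_{x\ge2}\int yw\,dy\le C_N\,\nu\,(1+Y)^{1/2}. \tag{12}
$$
On each vertical line $x\ge2$ we have $\int w^2dy\le2\|w\|_\infty^{3/2}m^{1/2}$ and $\|w\|_\infty^2\le2\|w\|_2\|w_y\|_2$, with norms taken in $y$. Thus
$$
\int w^2dy\le C\sqrt m,\qquad \int w^2dy\le Cm^{4/5}\Big(\int w_y^2\,dy\Big)^{3/5}. \tag{13}
$$

Next test with $w$ times a smooth nonnegative weight that vanishes for $x\le3$ and equals $x^{5/4}$ for $x\ge4$. This gives
$$\nu\int_{x>4}x^{5/4}|\nabla w|^2\le C(\sqrt m+Y).$$
By (13) and Hölder's inequality, $Y\le Cm^{4/5}\nu^{-3/5}(\sqrt m+Y)^{3/5}$. Hence $Y\le\sqrt m+Cm^2\nu^{-3/2}$, and (12) yields $Y\le C_N\sqrt\nu\,(1+Y)$. For small $\nu$, this gives the remaining bounds in (7). The solutions increase with $T$, and we let $T\to\infty$.

The difference of two solutions in $L^2\cap L^\infty$ tends to zero at infinity, by local elliptic estimates. It is bounded and vanishes on the axis except possibly at four points, so it is zero. Continuous dependence follows from uniqueness, interior compactness, and the uniform tail bounds in (7).

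To prove (8), put $\varphi=Gq=y-\psi$, so that $u\cdot\nabla\varphi=u_2=\varphi_x$. Let $\eta_T$ be a standard cutoff between $|z|=T$ and $|z|=2T$, and insert $\eta_T\varphi$ in (6). The terms with derivatives of $\eta_T$ are at most $C\|w\|_{L^2(|z|>T)}$. Therefore $\int\eta_Twu_2\to\nu\mathcal M$.

On the other hand, integration by parts, Caccioppoli's inequality and the boundedness of $\varphi$ give
$$
\Big|\int\eta_T\,q\,\varphi_x\Big|\le\frac CT\int_{T<|z|<2T}|\nabla\varphi|^2\le\frac CT+C\|q\|_{L^2(|z|>T/2)}\to0 .
$$
Subtracting the two limits proves (8). ∎

### 4.2 Proof of Theorem 4

**(a)** Take $\beta\in C_c^\infty(-2,-1)$ with $\int\beta^2=1$, and put $k=\beta(\psi/\delta)$. Testing $\Delta\psi=q$ with $\min\{\delta,(-\delta-\psi)_+\}$ gives
$$\int_{-2\delta<\psi<-\delta}|\nabla\psi|^2\le\delta\int_{\psi<0}|q|.$$
Hence $\nu\int|\nabla k|^2\le C\kappa\delta$.

The function $g=\log w$ is $C^2$ in $\mathbb H$ and satisfies $u\cdot\nabla g=\nu\Delta g+\nu|\nabla g|^2$. Since $u\cdot\nabla k=0$, the compactly supported field $J=k^2(gu-\nu\nabla g)$ satisfies
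$$\nabla\cdot J=\nu k^2|\nabla g|^2-2\nu k\nabla k\cdot\nabla g .$$
Integrating and applying the Cauchy–Schwarz inequality, we find
$$
\nu\int k^2|\nabla g|^2+\int|\nabla\cdot J|\le C\kappa\delta. \tag{14}
$$

Let $O$ be a component of $\{\psi<-2\delta\}$, and suppose that the interval $g(O)$ has length $o>0$. By Sard's theorem and the coarea formula, there are regular values $t_1$ and $t_2$, in its lowest and highest thirds, such that
$$
\nu\int_{g=t_i}k^2|\nabla g|\,dl\le C\kappa\delta/o. \tag{15}
$$

Choose a closed rectangle in $\mathbb H$ whose interior contains $\{\psi\le-\delta\}$. By the maximum principle, no regular level curve of $g$ is closed. So each level $t_i$ contains an arc from $O$ to the boundary of the rectangle. Join the two arcs by a simple path in $O$, shortening the arcs and the path so that they meet only at endpoints. Close the curve along the rectangle.

On the two connecting pieces of this Jordan curve, $J=0$. On the arc at level $t_i$, the flux of $k^2gu$ is $\pm t_i\int k^2d\psi=\pm t_i\delta$, and the two signs are opposite. The divergence theorem, with (14) and (15), gives
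$$\delta o/3\le C\kappa\delta\,(1+1/o).$$
This proves (a).

**(b)** The support of $w$ is bounded by (7). Passing to the limit in (6) gives $u\cdot\nabla w=0$. Taking for $\varphi$ a cutoff of $y$ gives $\int wu_2=0$. Part (a), with $\delta$ fixed, gives the assertion about $\{\psi<0\}$.

Now suppose $\Delta\psi\ge0$. For $\beta\in C_c^\infty(0,\infty)$, testing with $w_n\beta(\psi_n)^2$ gives
$$\int\beta(\psi_n)^2|\nabla w_n|^2\le4\int w_n^2|\nabla\beta(\psi_n)|^2\le C .$$
In the plane, functions with bounded Dirichlet integrals that obey the maximum and minimum principles are locally equicontinuous (the Courant–Lebesgue lemma). So $w_n\to w$ locally uniformly in $\{\psi>0\}$. There $w$ is continuous and lies in $H^1_{\rm loc}$, so it is constant along each regular streamline.

The Morse–Sard theorem holds for $W^{2,p}_{\rm loc}$ functions of two variables with $p>2$ [9]. Thus almost every $c>0$ is a regular value of $\psi$. For $|x|\ge1$, the level $\{\psi=c\}$ is a graph. So it contains exactly one unbounded curve $\gamma_c$, which runs from $x=-\infty$ to $x=+\infty$. Since $w$ has bounded support, $w=0$ on $\gamma_c$.

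Apply the maximum principle to $w_n$ in the part of a large rectangle above $\gamma_c$. It shows that $w_n\to0$ uniformly there. Below $\gamma_c$ we have $\psi\le c$, because $\psi$ is subharmonic. Letting $c\downarrow0$ completes the proof. ∎

### 4.3 Proof of Theorem 5

**Upper bound.** Split $w_n=w_n^{(1)}+w_n^{(2)}$ according to the data on the two plates. The maximum principle gives $w_n^{(1)}\le2\alpha_1$.

Let $\eta(x)$ decrease from $1$ to $0$ across $[X_n+r_n,X_n+2r_n]$, with $\eta'=-k^2$ and $k$ smooth. In this strip the horizontal velocity is at least $3/4$. Since $w_n^{(2)}$ vanishes on the axis wherever $\eta\ne0$,
$$
2\nu_n\int\eta|\nabla w_n^{(2)}|^2\le\int(w_n^{(2)})^2\big(-\tfrac34k^2+2\nu_n|kk'|\big)\le C\nu_n^2 .
$$
By Poincaré's inequality, $w_n^{(2)}\to0$ in $L^2$ on the eddy. Hence $\theta\le2\alpha_1$.

**Lower bound.** We follow the vorticity along the dividing streamline. Let $x_0=X-R\ell$ be the front stagnation point. Let $\mathcal C$ consist of the axis for $x\le x_0$, followed by the upper boundary of the eddy. By Proposition 1, $\mathcal C$ is a continuous graph over $x<X+R\ell$, and $U_1>0$ on it except at $x_0$.

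Near each compact arc of $\mathcal C$ that avoids $x_0$, the variables $x$ and $s=\psi_n/\sqrt{\nu_n}$ are $C^1$ coordinates, and $dz=\sqrt{\nu_n}\,dx\,ds/u_{n,1}$. Along a subsequence, $w_n$ converges weakly-$*$ in these coordinates to a bounded function $W\ge0$. It is defined for $s>0$ when $x<x_0$, and for all $s$ when $x>x_0$.

For a smooth test function $\varphi(x,s)$,
$$u_n\cdot\nabla\varphi+\nu_n\Delta\varphi=u_{n,1}\varphi_x+|u_n|^2\varphi_{ss}+O(\sqrt{\nu_n}).$$
Define $\tau$ on $\mathcal C$ by $d\tau=|U|^2dx/U_1=|U|\,dl$ and $\tau(x_0)=0$. Divide (6) by $\sqrt{\nu_n}$ and pass to the limit. We find that $W_\tau=W_{ss}$ for $\tau\ne0$, with boundary value $\alpha U_1$ at $s=0$ for $\tau<0$.

The first plate occupies a $\tau$-interval of length at least $3/4$ inside $[-3,-1/2]$. Since $W\ge0$, the Poisson formula for the heat equation on a half-line gives
$$
W(0-,s)\ge c\,\alpha_1s,\qquad 0<s<1. \tag{16}
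$$

We next carry this bound through the stagnation point. In (6) take $\varphi=\beta(s)\eta(x)$ with $\beta\in C_c^\infty(0,1)$. Here $\eta$ rises from $0$ to $1$ on $[x_0-2\varepsilon,x_0-\varepsilon]$ and falls back to $0$ on $[x_0+\varepsilon,x_0+2\varepsilon]$.

The quotient $\psi_n/y$ converges uniformly, and its limit is negative on the base of the eddy. So the support of $\varphi$ shrinks to an arc of $\mathcal C$. Its area tends to zero, and it eventually lies in $\{|z-x_0|<\rho\}$, where $\rho\to0$ as $\varepsilon\to0$.

Let $\tilde\eta$ be a cutoff between the radii $\rho$ and $2\rho$ about $x_0$. Then
$$
\nu_n^{-1/2}\int_{0<s<1}|u_n|^2\tilde\eta=-\int\min\{s_+,1\}\,(q_n\tilde\eta+\nabla\psi_n\cdot\nabla\tilde\eta)\le C\rho .
$$
This controls the term containing $\beta''$, and (6) yields
$$\Big|\iint W\beta\,\eta'\,dx\,ds\Big|\le C_\beta\,\rho .$$
Letting $\varepsilon\to0$ shows that the weak traces $W(0+,\cdot)$ and $W(0-,\cdot)$ agree on $(0,1)$. By (16), for $\tau>0$,
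$$
W(\tau,s)\ge c\,\alpha_1\int_0^1s'\,\frac{e^{-(s-s')^2/(4\tau)}}{\sqrt{4\pi\tau}}\,ds' . \tag{17}
$$

Let $\tau_1$ be the value of $\tau$ at the top of the eddy. The upper boundary has length at most $CR$, and $|U|\le C$, so $\tau_1\le CR$. By Green's identity, $\int y|U|\,dl$ over the upper boundary equals $\omega R^3\int_Ey$. Since $y\le CR$ there, $\tau_1\ge cR$. These constants are absolute by Proposition 1.

Since $R\le1$, (17) gives
$$W\ge c\,\alpha_1\sqrt R\qquad\text{for }\ \tau_1/2<\tau<\tau_1,\quad -3\sqrt R<s<-2\sqrt R .$$
So for large $n$ there is a point $z_n$ in this coordinate rectangle with $w_n(z_n)\ge c\alpha_1\sqrt R/2$.

Moving vertically down from $z_n$ decreases $\psi_n$ until we reach a fixed compact subset of the eddy. Hence $z_n$ lies in the same component of $\{\psi_n<-2\sqrt{\nu_nR}\}$ as any fixed interior point of the eddy. Apply Theorem 4(a) with $\delta=\sqrt{\nu_nR}$. Since
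$$\limsup_n\int_{\psi_n<0}|q_n|\le\omega R^2=R/V,$$
the number $\kappa$ is bounded by an absolute constant. Therefore $\theta\ge c_1\alpha_1\sqrt R$. ∎
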